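\documentclass[12pt]{article}
\usepackage{fullpage,amsfonts,amsthm,amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{rem}[lemma]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\A{{\cal A}}
\def\E{{\cal E}}
\def\F{{\cal F}}
\def\g{{\mathfrak g}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Ran}{\operatorname{Ran}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Soliton resolution for half-wave maps from the master equation of hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the half-wave maps flow on the line resolves every finite energy map into solitary waves, with no radiation. The target is the sphere, a complex Grassmannian, or any classical compact hermitian symmetric space. No assumption is made on the spectrum of the Lax operator or on the decay of the datum. We classify the solitary waves of Grassmannians and show that rational solutions are bounded in all Sobolev norms, answering two questions of G\'erard and Lenzmann. The starting point is to write the equation as the master equation of Bonechi, Qiu and Tarlini, with positive and negative frequencies in place of triangular matrices.
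\end{abstract}

\section{Introduction}

The half-wave maps equation $\partial_tu=u\times|D|u$, for $u:\R\times\R\to S^2$, is a continuum limit of the Haldane-Shastry spin chain \cite{ZS}. It is energy critical, and it has solitary waves of every speed in $(-1,1)$ and of arbitrarily small energy \cite{LS}. By means of the Pauli matrices it becomes the case $d=2$ of
\begin{equation}\label{hwm}
\partial_tU=-\frac i2\,[U,|D|U]\;,\qquad U(t,x)\in Gr(k,d)\;,
\end{equation}
where the Grassmannian is realized by hermitian matrices with $U^2=1$. The {\it soliton resolution} problem asks whether every finite energy solution separates into solitary waves as $t\to\pm\infty$. In this paper we prove that it does.

G\'erard and Lenzmann found a Lax pair in \cite{GL1}. In \cite{GL2} they derived an explicit formula for smooth solutions and proved that rational data give global solutions. They also proved resolution for those rational data whose Lax operator has simple discrete spectrum. They asked whether a multiple eigenvalue can produce a rational solution with unbounded Sobolev norms. They also recorded as open the classification of solitary waves for targets other than $S^2$; the sphere had been treated by Lenzmann and Schikorra \cite{LS}. Well-posedness in the energy space was proved on the circle in \cite{GL3}, where the case of the line is announced. The strongest resolution theorem that we know is due to Tang and Tian \cite{TT}. It concerns data that differ from a constant by a square integrable function, and it requires a spectral assumption that holds on a dense set. We remove both the decay and the spectral assumption.

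Our point of view comes from a finite dimensional problem. Bonechi, Qiu and Tarlini \cite{BQT} diagonalized the Nijenhuis tensor of the Bruhat-Poisson structure on the classical compact hermitian symmetric spaces. They placed the moment map in a representation where it has only two eigenvalues. There the Nijenhuis tensor acts through a {\it master equation}, with one triangular factor on each side. Such an equation passes to the corners of the matrix, and by taking traces one finds that the eigenvalues of the corners are Nijenhuis eigenvalues. We regard $U(x)$ as a matrix in frequency space, so that the triangular parts of a function $\eta$ are its positive and negative frequency parts $\eta_\pm$. Equation (\ref{hwm}) becomes
$$
\partial_tU+N_U(\partial_xU)=0\;,\qquad N_U\,\eta=U\eta_++\eta_-U\;,
$$
and the corner is the Toeplitz operator $T$ used in \cite{GL2}. A solitary wave is then a point where $\partial_xU$ is an eigenvector of $N_U$.

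Let us describe the results. We call $v_j$ the eigenvalues of $T$ in $(-1,1)$ and $m_j$ their multiplicities. A trace of the master equation shows that a solitary wave of speed $v$ has $v$ as its only such eigenvalue. In Theorem \ref{thm_waves} we deduce that solitary waves are given by rational inner matrix functions. The argument works directly at finite energy and needs no regularity theory. The main result is Theorem \ref{thm_main}: for every finite energy datum, the eigenvalue $v_j$ produces solitary waves of speed $v_j$ and total degree $m_j$, and these waves carry all the energy. When the datum is a square integrable perturbation of a constant, Theorem \ref{thm_fixed} shows that each eigenvalue produces exactly one wave. This wave is explicit and is the same for $t\to+\infty$ and $t\to-\infty$. For rational data the convergence holds in all Sobolev norms (Theorem \ref{thm_rational}), so there is no rational turbulence.

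Some of our tools are borrowed. The flow of Section \ref{sec_flow} is the one given by the explicit formula of \cite{GL2}, and Lemma \ref{lem_stab} is a version of the stability principle of \cite{GL3}. We include the proofs because we need the flow on the whole energy space, but we claim no novelty for its existence. The use of an explicit formula in a moving frame goes back to \cite{GL2}; see \cite{GG} for the Benjamin-Ono equation. The selection of scales in Section \ref{sec_res} follows the pattern of profile decompositions \cite{G}.

The paper is organized as follows. Section 2 collects the analytic background and Section 3 introduces the master equation. Solitary waves are classified in Section 4 and the flow is constructed in Section 5. Resolution is proved in Section 6 for the energy space and in Section 7 for decaying data. Section 8 treats the other classical targets.

\bigskip
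\noindent{\bf Notations}. We write $\dagger$ for the adjoint of a matrix and $*$ for the adjoint of an operator. The norm $|\cdot|$ on matrices is the Hilbert-Schmidt one, and $Gr(k,d)=\{U=U^\dagger,\ U^2=1,\ \Tr U=2k-d\}$. The Fourier transform is $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, and $|D|$ has symbol $|\xi|$. A prime denotes $\partial_x$. The scalar product $(\cdot,\cdot)$ of $L^2(\R,\C^d)$ is linear in the first entry. We denote by $\Pi$ the projection on the Hardy space $L^2_+=\{{\rm supp}\,\hat f\subset[0,\infty)\}$. Elements of $L^2_+$ are holomorphic functions on the upper half plane $\C_+$, and $|f(z)|\le(4\pi\Im z)^{-1/2}\|f\|$.

\section{Generalities}

\subsection{The energy space}\label{sub_energy}

The energy of a matrix valued function is
$$
E(W)=\frac1{8\pi^2}\iint\frac{|W(x)-W(y)|^2}{|x-y|^2}\,dx\,dy\;.
$$
It is a multiple of the squared $\dot H^{1/2}$ seminorm, and it is invariant under translations and dilations. The bounded functions of finite energy form an algebra $\A$. The {\it energy space} $\E$ is the set of elements of $\A$ with values in $Gr(k,d)$. Convergence in $\E$ means convergence in $L^1_{loc}$ together with $E(U_n-U)\to0$.

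We say that a sequence converges {\it weakly in $\A$} if it is bounded in $L^\infty$ and in energy and converges almost everywhere. This notion is preserved by products, and it implies weak convergence in $\dot H^{1/2}$. By Rellich's theorem, every sequence bounded in $L^\infty$ and in energy has such a subsequence.

For $W\in\A$ the derivative lies in $\dot H^{-1/2}$ and splits as $W'=W'_++W'_-$ according to the sign of the frequency. The pairings $\langle W'_\pm,\varphi\rangle=\int\Tr(\varphi W'_\pm)$ are defined by duality for all $\varphi\in\A$. Products with $V\in\A$ are defined by $\langle VW'_\pm,\varphi\rangle=\langle W'_\pm,\varphi V\rangle$ and $\langle W'_\pm V,\varphi\rangle=\langle W'_\pm,V\varphi\rangle$. The Leibniz rule holds, by mollification. Every $\varphi\in\A$ is a weak limit in $\A$ of functions in $C_c^\infty$, obtained by mollifying and multiplying by cutoffs $\chi(x/n)$. Hence an identity between such products that holds in the sense of distributions also holds against all of $\A$.

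The Cayley map $\omega=(x-i)/(x+i)$ identifies $\A$ with $H^{1/2}\cap L^\infty$ on the circle. It preserves the pairings above, because Stokes' formula writes $\langle W'_+,\varphi\rangle$ as $\iint\Tr(d\varphi\wedge\partial W)$ in terms of harmonic extensions, and likewise for $W'_-$. The map $f\mapsto(x+i)^{-1}f\circ\omega$ is a multiple of a unitary from $L^2$ of the circle to $L^2(\R)$. It respects the Hardy spaces and the multiplication operators.

\subsection{The corner operator}

For a bounded matrix function $W$ we define the Toeplitz and Hankel operators on $L^2_+$ by
$$
T_Wf=\Pi(Wf)\;,\qquad H_Wf=(1-\Pi)(Wf)\;.
$$
The kernel of $[\Pi,W]$ is $(W(x)-W(y))/2\pi i(x-y)$. So $H_W$ is Hilbert-Schmidt for $W\in\A$, and $E(W)=\Tr H_W^*H_W$ when $W$ is hermitian.

Let $U\in\E$ and $T=T_U$. From $U^2=1$ we get
$$
K:=1-T^2=H_U^*H_U\;,
$$
which is of trace class. The spectrum of $T$ in $(-1,1)$ therefore consists of isolated eigenvalues $v_1,v_2,\ldots$, taken distinct, with finite multiplicities $m_j$. There may be finitely many of them. We call $\F_j$ the eigenspaces and $P_j$ the orthogonal projections on them. We have
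\begin{equation}\label{energy}
E(U)=\Tr K=\sum_jm_j(1-v_j^2)\;.
\end{equation}

\subsection{The shift semigroup}

Let $S(\xi)$, $\xi\ge0$, be multiplication by $e^{i\xi x}$ on $L^2_+$. It is a semigroup of isometries with generator $iX$, where $X$ is multiplication by $x$. The adjoint $X^*$ acts as $i\partial_\xi$ on the domain $\{\hat f\in H^1(0,\infty)\}$. On this domain we put $If=\hat f(0^+)$. Then $\Dom X=\ker I$, we have $X^*f=xf+If/2\pi i$, and
\begin{equation}\label{green}
(X^*f,g)-(f,X^*g)=-\frac i{2\pi}\,(Ig)^\dagger If\;.
\end{equation}
For $z\in\C_+$ and $f\in L^2_+$ one has $f(z)=\frac1{2\pi i}I(X^*-z)^{-1}f$. The function $k_z=(x-\bar z)^{-1}$ satisfies
$$
X^*(k_ze)=\bar z\,k_ze\;,\qquad I(k_ze)=-2\pi i\,e\;,\qquad e\in\C^d\;,
$$
and $\pi^{-1}(\Im z)|k_z|^2$ is the Poisson kernel.

A Toeplitz operator coincides with all of its corners: $S(\xi)^*T_WS(\xi)=T_W$. Conversely, every bounded operator with this property is some $T_W$ (the Brown-Halmos theorem). Indeed, it extends to an operator on $L^2(\R)$ that commutes with all the functions $e^{i\xi x}$.

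\section{The master equation}

A tangent vector at $U$ is a hermitian function $\eta$ with $U\eta+\eta U=0$. For such $\eta$ we define
\begin{equation}\label{master}
N_U\,\eta=\frac12\,[U,\eta_+-\eta_-]=U\eta_++\eta_-U\;.
\end{equation}
The second equality holds because $U\eta_-+\eta_+U=-(U\eta_++\eta_-U)$. Up to normalization, this is the formula for the Nijenhuis tensor in \cite[Section 6]{BQT}, with the standard $r$-matrix replaced by the Hilbert transform. We will not need its torsion.

For $U\in\E$ the Leibniz rule gives $UU'+U'U=0$, and $|D|U=-i(U'_+-U'_-)$. Thus (\ref{hwm}) is equivalent to
\begin{equation}\label{hwm2}
\partial_tU+N_U(U')=0\;.
\end{equation}

The mechanism of \cite{BQT} carries over at once. Assume that $\eta_\pm$ are bounded. Since $\eta_+$ preserves $L^2_+$ and $\eta_-$ preserves its complement, (\ref{master}) closes on the corner:
$$
T_{N_U\eta}=T\,T_{\eta_+}+T_{\eta_-}T\;.
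$$
For $f,g\in\F_j$ it follows that $(T_{N_U\eta}f,g)=v_j(T_\eta f,g)$. In this sense the $v_j$ are eigenvalues of $N_U$. The next proposition is the converse that we need. It also covers $\eta=U'$, which is only a distribution.

\begin{proposition}\label{prop_trace}
Let $U\in\E$ and $v\in\R$. If $N_U(U')=vU'$ in the sense of distributions, then $H_U(T-v)=0$.
\end{proposition}
{\it Proof}. We move to the circle and write $U=\sum U_a\omega^a$. Let $a^\pm=\max(\pm a,0)$. By Subsection \ref{sub_energy} we can test the equation against constant matrices times $\omega^n$. This gives
\begin{equation}\label{fourier}
\sum_{a+b=-n}(a^--b^+)\,U_aU_b=v\,n\,U_{-n}\;,\qquad n\ge1\;.
\end{equation}
The series converges absolutely because $\sum|a||U_a|^2<\infty$.

The block of $M=H_U(T-v)$ in row $-l$ and column $j$, with $l\ge1$ and $j\ge0$, is
$$
M_{lj}=\sum_{p\ge0}U_{-l-p}U_{p-j}-vU_{-l-j}\;.
$$
We sum over $l+j=n$. A product $U_aU_b$ with $a+b=-n$ appears once for each $l$ with $1\le l\le\min(n,-a)$. The number of such $l$ is $\min(n,a^-)=a^--b^+$. So (\ref{fourier}) says that $\sum_{l+j=n}M_{lj}=0$ for all $n$. Hankel matrices are constant along these antidiagonals, hence
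$$
\Tr\,[H_W^*H_U(T-v)]=0\qquad\hbox{for all }W\in\A\;.
$$
Take $W=UY$, where $Y$ is a matrix polynomial in $\omega$. Then $H_W=H_UT_Y$, and we get $\Tr[T_Y^*K(T-v)]=0$. Since $K(T-v)$ is selfadjoint, complex conjugation gives the same identity with $T_Y$ in place of $T_Y^*$. Therefore $\Tr[T_YK(T-v)]=0$ for every trigonometric polynomial $Y$.

Now let $Y$ run through the Fej\'er means of $U-v$. The operators $T_Y$ stay bounded and converge strongly to $T-v$, and $K$ is of trace class. We obtain $\Tr[(T-v)K(T-v)]=0$. This trace is the squared Hilbert-Schmidt norm of $H_U(T-v)$. \qed

\section{Solitary waves}

\begin{defn}
A {\it solitary wave} of speed $v\in\R$ is a non constant $Q\in\E$ such that $Q(x-vt)$ solves (\ref{hwm}) in the sense of distributions. Equivalently, $N_Q(Q')=vQ'$.
\end{defn}

\begin{theorem}\label{thm_waves}
For a non constant $Q\in\E$ and $v\in\R$ the following are equivalent:
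\begin{itemize}
\item[$i$)] $Q$ is a solitary wave of speed $v$;
\item[$ii$)] $v$ is the only eigenvalue of $T_Q$ in $(-1,1)$;
\item[$iii$)] $|v|<1$ and, for a constant orthogonal splitting $\C^d=V_+\oplus V_-\oplus V_0$,
$$
Q=\begin{pmatrix}v&\rho\,\Theta&0\\ \rho\,\Theta^\dagger&-v&0\\0&0&C\end{pmatrix},\qquad\rho=\sqrt{1-v^2}\;.
$$
Here $C$ is a constant hermitian involution, and $\Theta(x):V_-\to V_+$ is rational, has no poles in $\C_+$, and is unitary for $x\in\R$.
\end{itemize}
In this case the multiplicity of $v$, which we call $\deg Q$, is the number of zeros of $\det\Theta$ in $\C_+$. Moreover $E(Q)=(1-v^2)\deg Q$.
\end{theorem}
{\it Proof}. Let $\F=(\ker H_Q)^\perp$. It is the closed span of the eigenvectors of $T_Q$ with eigenvalue in $(-1,1)$, and it is not zero because $Q$ is not constant. So $i$) implies $ii$) by Proposition \ref{prop_trace}.

Assume $ii$). Then $\F$ is finite dimensional and $T_Q=v$ on it. We work on the circle. Since $\ker H_Q$ is invariant under multiplication by $\omega$, the space $\F$ is invariant under the backward shift. For $f\in\F$ put $h=\rho^{-1}H_Qf$. Using $Q^2=1$ we have
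\begin{equation}\label{pair}
Qf=vf+\rho h\;,\qquad Qh=\rho f-vh\;.
\end{equation}
If $(\tilde f,\tilde h)$ is a second such pair, then pointwise
$$
\tilde h^\dagger f=\rho^{-1}\tilde f^\dagger(Q-v)f=\tilde f^\dagger h\;.
$$
The left side has only positive frequencies and the right side has only negative ones, so both vanish. In terms of Fourier coefficients, $\sum_{l+j=n}\tilde h_{-l}^\dagger f_j=0$ for $n\ge1$, where $l\ge1$ and $j\ge0$. We subtract the same identity for the backward shift of $f$ at the index $n-1$, and we are left with $\tilde h^\dagger_{-n}f_0=0$. By shifting $f$ repeatedly we get $\tilde h_{-n}^\dagger f_j=0$ for all $n$ and $j$.

Let $V_+$ and $V_-$ be the spans of the Fourier coefficients of the elements of $\F$ and of $\Ran H_Q$, respectively. We have just shown that they are orthogonal. Let $V_0$ be the complement of their sum. For $e\in\C^d$ we have
$$
\sum_{n\ge1}Q_{-n}e\,\omega^{-n}=H_Qe\;,\qquad\sum_{n\ge1}Q_ne\,\omega^{n-1}=H_Q^*(\omega^{-1}e)\in\F\;.
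$$
So, for $n\ge1$, the matrix $Q_n=Q_{-n}^\dagger$ has range in $V_+$ and vanishes on $V_-^\perp$. It follows that the $(+-)$ block of $Q$ is holomorphic, and that all blocks other than $(+-)$ and $(-+)$ are constant. The $(+-)$ block is rational, because a finite dimensional space invariant under the backward shift consists of rational functions.

The $V_+$ and $V_0$ components of the first equation in (\ref{pair}) give $Q_{++}=v$ and $Q_{0+}=0$. The second equation gives $Q_{--}=-v$ and $Q_{0-}=0$. Finally, $Q^2=1$ says that $\Theta=Q_{+-}/\rho$ is unitary. This proves $iii$).

Assume $iii$). On $V_+\oplus V_-$ we compute
$$
QQ'_++Q'_-Q=\begin{pmatrix}0&v\rho\,\Theta'\\ v\rho\,(\Theta^\dagger)'&\rho^2(\Theta^\dagger\Theta)'\end{pmatrix}=vQ'\;,
$$
which is $i$). The space $\F$ is the complement of $\Theta L^2_+(V_-)$ in $L^2_+(V_+)$, and its dimension is the number of zeros of $\det\Theta$. The value of the energy follows from (\ref{energy}). \qed

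\begin{example}
For $d=2$ the spaces $V_\pm$ are lines and $\Theta$ is a finite Blaschke product. The wave runs along a circle of radius $\sqrt{1-v^2}$ on the sphere, and we recover the theorem of \cite{LS}. For $v=0$ and any $d$, the theorem lists all the half-harmonic maps of finite energy from $\R$ to $Gr(k,d)$.
\end{example}

\section{The flow}\label{sec_flow}

Fix $U_0\in\E$, with corner $T$, and put $X_t=X+tT$. This is a bounded symmetric perturbation of $X$, so $iX_t$ generates a semigroup of isometries $S_t(\xi)$. For $f,g\in\Dom X$ we have $(TXf,g)=(Tf,Xg)$, and hence the same identity holds with $X_t$. By differentiating in $\xi$ we find
\begin{equation}\label{corner}
S_t(\xi)^*\,T\,S_t(\xi)=T\;.
\end{equation}

\begin{lemma}\label{lem_stab}
$S_t(\xi)^*\to0$ strongly as $\xi\to\infty$.
\end{lemma}
{\it Proof}. We have to show that ${\cal U}=\bigcap_\xi\Ran S_t(\xi)$ is zero. This space reduces every $S=S_t(\xi)$, and $S$ is unitary on it. From (\ref{corner}) we get
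$$
S^*KS=K-S^*T(1-SS^*)TS\;.
$$
The traces of $K$ and of $S^*KS$ over an orthonormal basis of ${\cal U}$ are finite and equal. Hence $(1-SS^*)TS$ vanishes on ${\cal U}$, that is, $T{\cal U}\subset\Ran S$. This holds for all $\xi$, so ${\cal U}$ reduces $T$.

The part of $X_t$ in ${\cal U}$ is selfadjoint, and therefore so is the part of $X=X_t-tT$. Then $S(\xi)$ is unitary on ${\cal U}$, and ${\cal U}\subset\bigcap_\xi\Ran S(\xi)=0$. \qed

\begin{proposition}\label{prop_flow}
The formula
\begin{equation}\label{Phi}
\Phi_tf(z)=\frac1{2\pi i}\,I(X^*+tT-z)^{-1}f
\end{equation}
defines a unitary operator on $L^2_+$, and there is a unique $U(t)\in\E$ such that
\begin{equation}\label{intertwine}
\Phi_tT\Phi_t^*=T_{U(t)}\;,\qquad\Phi_t(X+tT)\Phi_t^*=X\;,\qquad I\Phi_t=I\;.
\end{equation}
The map $(t,U_0)\mapsto U(t)$ is a continuous flow on $\E$. It preserves the energy and solves (\ref{hwm}) in the sense of distributions.
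\end{proposition}
{\it Proof}. For $f\in\Dom X^*$ define $\widehat{\Phi_tf}(\xi)=IS_t(\xi)^*f$. By (\ref{green}),
$$
\partial_\xi\|S_t(\xi)^*f\|^2=-\frac1{2\pi}\,|IS_t(\xi)^*f|^2\;.
$$
By Lemma \ref{lem_stab}, $\Phi_t$ extends to an isometry. It satisfies $\Phi_tS_t(\xi)^*=S(\xi)^*\Phi_t$. The vector $g=\Phi_tS_t(\xi)f$ has $S(\xi)^*g=\Phi_tf$ and $\|g\|=\|\Phi_tf\|$, so $g=S(\xi)\Phi_tf$. Thus the range of $\Phi_t$ is invariant under $S(\xi)$ and $S(\xi)^*$.

Let $u$ be orthogonal to the range, and let $f\in\Dom X^*$. Pair $u$ with $S(a)(1-S(\epsilon)S(\epsilon)^*)\Phi_tf$, divide by $\epsilon$, and let $\epsilon\to0$. We get $(If)^\dagger\hat u(a)=0$ at every Lebesgue point $a$. Since $If$ is arbitrary, $u=0$. So $\Phi_t$ is unitary. The last two identities of (\ref{intertwine}) follow, and they imply (\ref{Phi}).

By (\ref{corner}), $\Phi_tT\Phi_t^*=T_{U(t)}$ for a unique bounded hermitian $U(t)$. As $\xi\to\infty$, the operator $S(\xi)^*(1-T_{U(t)}^2)S(\xi)$ converges strongly to $T_{1-U(t)^2}$. It also converges to zero, because $1-T_{U(t)}^2$ is compact. Hence $U(t)^2=1$ and $E(U(t))=\Tr K$. The function $\Tr U(t)$ is integer valued and of finite energy, so it does not depend on $x$ \cite{BN}. It does not depend on $t$ either, by the continuity proved below. The group law follows from (\ref{Phi}) and (\ref{intertwine}).

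Fix $z\in\C_+$ and $e\in\C^d$, and write $k=k_z$. The vector $\kappa_t=\Phi_t^*(ke)$ satisfies $X_t^*\kappa_t=\bar z\kappa_t$ and $I\kappa_t=I(ke)$. So $\kappa_t-ke\in\Dom X$, and
\begin{equation}\label{poisson}
\int e^\dagger U(t)e\,|k|^2dx=(T\kappa_t,\kappa_t)\;,\qquad\kappa_t=ke-t\,(X+tT-\bar z)^{-1}T(ke)\;.
\end{equation}
If $U_0^n\to U_0$ in $\E$ and $t_n\to t$, the corners converge strongly, and so do the resolvents in (\ref{poisson}). Hence the Poisson integrals of $U^n(t_n)$ converge to that of $U(t)$, and $U^n(t_n)\to U(t)$ weakly-$*$ in $L^\infty$. All these functions have pointwise norm $\sqrt d$, so the convergence holds in $L^2_{loc}$. The energies converge as well, and therefore the convergence holds in $\E$.

It remains to verify (\ref{hwm2}). Write $U=U_0$ and $F=T(ke)$. Both $Uke$ and $F$ are in $H^{1/2}$. The derivative of (\ref{poisson}) at $t=0$ is $-2\Re(kF,F)$. On the other hand, Cauchy's formula gives, for $w\in\C_+$,
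$$
\partial_w\big((w-\bar z)F(w)\big)=\frac1{2\pi i}\int\frac{U(x)e}{(x-w)^2}\,dx=U'_+(w)e\;.
$$
This means $kU'_+e=F'+kF$. Since $U'_-=(U'_+)^\dagger$ and $\Re(F',F)=0$, we obtain
$$
\langle N_U(U'),|k|^2ee^\dagger\rangle=2\Re(kU'_+e,Uke)=2\Re(F'+kF,F)=2\Re(kF,F)\;.
$$
By the group law, (\ref{hwm2}) holds at all times when tested against Poisson kernels. These span a dense subspace of the functions $\varphi(\omega)/(1+x^2)$ with $\varphi$ smooth on the circle, and the latter space contains $C_c^\infty(\R)$. \qed

\begin{rem}\label{rem_dense}
For rational data, formula (\ref{explicit}) below is the explicit formula of \cite{GL2}. So $U(t)$ is the global smooth solution found there. Rational maps are dense in $\E$ \cite{GL2}, hence $U(t)$ is the only continuous extension of that flow.

The density holds for maps into any adjoint orbit $M$ of a compact simply connected group $G$. Indeed, smooth loops are dense in $H^{1/2}(S^1,M)$ \cite{BN}. They lift to $G$ because the stabilizer is connected, and polynomial loops are dense in the smooth loops of $G$ \cite[Proposition 3.5.3]{PS}.
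\end{rem}

\section{Resolution in the energy space}\label{sec_res}

Let $U(t)$ be the solution with datum $U_0\in\E$, and let $|t_n|\to\infty$. A {\it frame} is a sequence $z_n=x_n+iy_n$ in $\C_+$. Two frames are {\it orthogonal} if their hyperbolic distance tends to infinity. To a frame we attach
$$
U_n(x)=U(t_n,x_n+y_nx)\;,\qquad R_nf(x)=y_n^{1/2}f(x_n+y_nx)\;,\qquad\Gamma_n=R_n\Phi_{t_n}\;.
$$
The operator $\Gamma_n$ is unitary and $\Gamma_nT\Gamma_n^*=T_{U_n}$. After passing to a subsequence, $U_n$ converges weakly in $\A$ to some $Q\in\E$, and $\Gamma_n$ converges weakly to a contraction $\Gamma$. We call $(Q,\Gamma)$ the {\it limit} of the frame. Since $T_{U_n}\to T_Q$ strongly, we have $\Gamma T=T_Q\Gamma$.

The first lemma shows that a frame sees only one eigenvalue.

\begin{lemma}\label{lem_frame}
Assume that $\Gamma\F_j\neq0$. Then $z_n/t_n\to v_j$, and $Q$ is a solitary wave of speed $v_j$. For $u\in\ker(T_Q-v_j)$ the vectors $\Gamma_n^*u$ converge in norm to $\Gamma^*u$. These limits form a subspace ${\cal G}\subset\F_j$ of dimension $\deg Q$. Finally, $\Gamma$ vanishes on the complement of ${\cal G}$ in $\F_j$, and on $\F_l$ for $l\neq j$.
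\end{lemma}
{\it Proof}. Let $f\in\F_j$ and $g\in\Dom X$. By (\ref{intertwine}),
$$
\|(x-v_jt)\Phi_tg\|=\|Xg+t(T-v_j)g\|\le\|Xg\|+2|t|\,\|f-g\|\;.
$$
Since $\Dom X$ is dense, the mass of $\Phi_tf$ outside $\{|x-v_jt|\le\epsilon|t|\}$ tends to zero for every $\epsilon>0$. So there are $\epsilon_n\to0$ such that the mass of $\Phi_{t_n}f$ outside $J_n=\{|x-v_jt_n|\le\epsilon_n|t_n|\}$ tends to zero.

Choose $f$ with $\Gamma f\neq0$, and $L$ such that $\Gamma f$ does not vanish identically on $[-L,L]$. The measure of $[-L,L]\cap y_n^{-1}(J_n-x_n)$ must then stay bounded below for large $n$. This forces $y_n=O(\epsilon_n|t_n|)$ and $|x_n-v_jt_n|\le\epsilon_n|t_n|+Ly_n$. Hence $z_n/t_n\to v_j$. In particular, $\Gamma\F_l=0$ for $l\neq j$.

Now let $T_Qu=vu$ with $|v|<1$ and $u\neq0$. Then
$$
\|(T-v)\Gamma_n^*u\|=\|(T_{U_n}-v)u\|\to0\;,
$$
so $v=v_l$ for some $l$. Since $v_l$ is isolated, $(1-P_l)\Gamma_n^*u\to0$. Since $P_l$ has finite rank, $\Gamma_n^*u$ converges in norm to $\Gamma^*u\in\F_l$. Then $\|\Gamma^*u\|=\|u\|$, so $\Gamma\F_l\neq0$ and $l=j$.

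On the other hand $0\neq\Gamma\F_j\subset\ker(T_Q-v_j)$. Thus $v_j$ is the only eigenvalue of $T_Q$ in $(-1,1)$, and Theorem \ref{thm_waves} applies. If $f\in\F_j$ is orthogonal to ${\cal G}$, then $\Gamma f$ both belongs to $\ker(T_Q-v_j)$ and is orthogonal to it, so $\Gamma f=0$. \qed

\medskip
The second lemma shows that an eigenfunction cannot disperse. For $F\in L^2_+$ put $\sigma(F)=\sup_{z\in\C_+}(\Im z)^{1/2}|F(z)|$.

\begin{lemma}\label{lem_nodisp}
There is a constant $c$, depending only on $d$, such that
$$
\|H_UF\|^2\le c\,E(U)\,\|F\|\,\sigma(F)\qquad\hbox{for all }U\in\E,\ F\in L^2_+\;.
$$
\end{lemma}
{\it Proof}. Let $F^\sharp(x)=\sup_{y>0}|F(x+iy)|$. The Hardy-Littlewood maximal theorem gives $\|F^\sharp\|\le c\|F\|$. Therefore
\begin{equation}\label{L4}
\iint_{\C_+}|F|^4\le\iint\min\Big(F^\sharp(x)^4,\frac{\sigma(F)^4}{y^2}\Big)dy\,dx=2\sigma(F)^2\|F^\sharp\|^2\le c\,\sigma(F)^2\|F\|^2\;.
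\end{equation}
In particular $\|F\|_{L^4(\C_+)}\le c\|F\|$.

Let $h$ be orthogonal to $L^2_+$, so that $\bar h\in L^2_+$. Then $(H_UF,h)=\sum_{a,b}\int U_{ab}\,G_{ab}$, with $G_{ab}=\bar h_aF_b$. Assume first that $\hat F$ and $\hat h$ are smooth and compactly supported away from $0$. By Plancherel's formula, $\int_0^\infty|\hat G_{ab}|^2d\xi/\xi=4\pi\iint_{\C_+}|G_{ab}|^2$. The Cauchy-Schwarz inequality then gives
$$
|(H_UF,h)|\le c\,E(U)^{1/2}\,\|F\|_{L^4(\C_+)}\|\bar h\|_{L^4(\C_+)}\;.
$$
This extends to all $F$ and $h$ by density, and we conclude with (\ref{L4}). \qed

\begin{theorem}\label{thm_main}
Let $U_0\in\E$, and let $v_1,\ldots,v_J$ be the first $J$ eigenvalues of its corner. Every sequence $|t_n|\to\infty$ has a subsequence along which there are finitely many solitary waves $Q_\alpha$ and pairwise orthogonal frames $z_n^\alpha=x_n^\alpha+iy_n^\alpha$ with the following properties:
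\begin{itemize}
\item[$i$)] the speed of $Q_\alpha$ is one of $v_1,\ldots,v_J$, and it is the limit of $z_n^\alpha/t_n$;
\item[$ii$)] for each $j\le J$, the degrees of the waves of speed $v_j$ add up to $m_j$;
\item[$iii$)] $\displaystyle\lim_{n\to\infty}E\Big(U(t_n)-\sum_\alpha Q_\alpha\Big(\frac{x-x_n^\alpha}{y_n^\alpha}\Big)\Big)=\sum_{j>J}m_j(1-v_j^2)$.
\end{itemize}
In particular, the $\dot H^{1/2}$ distance from $U(t)$ to the set of finite sums of solitary waves tends to zero as $t\to\pm\infty$.
\end{theorem}
{\it Proof}. We select the frames one at a time, passing to a subsequence at each step. Suppose that we have pairwise orthogonal frames, with limits $(Q_\alpha,\Gamma_\alpha)$. Suppose that each satisfies the hypothesis of Lemma \ref{lem_frame} for some $j\le J$, and let ${\cal G}_\alpha$ be the corresponding subspaces.

For $\alpha\neq\beta$, orthogonality of the frames implies that $R_n^\alpha(R_n^\beta)^*\to0$ weakly. The norm convergence in Lemma \ref{lem_frame} then gives
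$$
(\Gamma_\alpha^*u,\Gamma_\beta^*\tilde u)=\lim_n\big((R_n^\alpha)^*u,(R_n^\beta)^*\tilde u\big)=0
$$
for eigenvectors $u$ of $T_{Q_\alpha}$ and $\tilde u$ of $T_{Q_\beta}$ with eigenvalues in $(-1,1)$. So the ${\cal G}_\alpha$ are mutually orthogonal.

Suppose that they do not fill $\F_1\oplus\cdots\oplus\F_J$. Then some $\F_j$ with $j\le J$ contains a unit vector $f$ orthogonal to all of them. By Lemma \ref{lem_frame}, $\Gamma_\alpha f=0$ for every $\alpha$. The functions $F_n=\Phi_{t_n}f$ satisfy $\|H_{U(t_n)}F_n\|^2=1-v_j^2$. By Lemma \ref{lem_nodisp} there are $\delta>0$ and points $z_n$ with $y_n^{1/2}|F_n(z_n)|\ge\delta$. We take $z_n$ as a new frame. Its limit satisfies $|\Gamma f(i)|\ge\delta$, so $\Gamma\F_j\neq0$.

The new frame is orthogonal to the previous ones. If not, for some $\alpha$ and along a subsequence, $(z_n-x_n^\alpha)/y_n^\alpha$ would converge to a point $\zeta\in\C_+$. Weak convergence in $L^2_+$ implies locally uniform convergence in $\C_+$, so we would get $\Gamma_\alpha f(\zeta)\neq0$, a contradiction.

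Each step adds a non zero subspace, so the process stops after at most $m_1+\cdots+m_J$ steps. At that point $i$) and $ii$) hold.

To prove $iii$), expand the quadratic form $E$. The product of two different rescaled waves tends to zero, because their frames are orthogonal. The product of $U(t_n)$ with the rescaled $Q_\alpha$ tends to $E(Q_\alpha)$, by scale invariance and weak convergence. So the limit in $iii$) is $E(U_0)-\sum_\alpha E(Q_\alpha)$. By Theorem \ref{thm_waves} and $ii$), we have $\sum_\alpha E(Q_\alpha)=\sum_{j\le J}m_j(1-v_j^2)$, and we conclude with (\ref{energy}).

The right side of $iii$) can be made arbitrarily small by the choice of $J$, and the sequence $t_n$ was arbitrary. This proves the last statement. \qed

\section{Data with a limit at infinity}

We now assume that $U_0=U_\infty+V$, with $U_\infty\in Gr(k,d)$ and $V\in L^2$. We regard $b=\Pi V$ as an operator $\C^d\to L^2_+$, so that $b^*f=\int Vf\,dx$.

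If $f\in\Dom X^*$, then $xVf=VX^*f-V\,If/2\pi i$ is in $L^2$. It follows that $Tf\in\Dom X^*$ and that
\begin{equation}\label{comm}
X^*Tf-TX^*f=\frac i{2\pi}\,b\,If\;,\qquad ITf=U_\infty If+b^*f\;.
\end{equation}
By (\ref{intertwine}), the same identities hold with $T_{U(t)}$ and $b_t=\Phi_tb$ in place of $T$ and $b$. We apply (\ref{green}) to $f=T_{U(t)}(k_ze)$ and $g=k_ze$. In this case $X^*f=\bar zf+b_te$ and $If=-2\pi i(U_\infty+b_t(z)^\dagger)e$, and we obtain
$$
\frac{\Im z}\pi\int e^\dagger U(t)e\,|k_z|^2dx=e^\dagger\big(U_\infty+b_t(z)+b_t(z)^\dagger\big)e\;.
$$
Therefore
\begin{equation}\label{explicit}
U(t)=U_\infty+b_t+b_t^\dagger\;,\qquad b_t(z)=\frac1{2\pi i}\,I(X^*+tT-z)^{-1}b\;.
\end{equation}

The next lemma is what makes a spectral assumption unnecessary.

\begin{lemma}\label{lem_A}
We have $\F_j\subset\Dom X^*$. The spectrum of $A_j=P_jX^*|_{\F_j}$ lies in the open lower half plane, whatever the multiplicity $m_j$ is.
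\end{lemma}
{\it Proof}. Let $f\in\F_j$. Then $(U_\infty-v_j)f=-\Pi(Vf)$ and $Vf\in L^1$, so $\hat f$ is bounded. The low frequency part $f_\xi=(1-S(\xi)S(\xi)^*)f$ thus satisfies $\|f_\xi\|_\infty=O(\xi)$. Since $T$ equals its corners and $S(\xi)^*U_\infty f_\xi=0$, we have
$$
(T-v_j)S(\xi)^*f=-S(\xi)^*\,\Pi(Vf_\xi)=O(\xi)\;.
$$
Put $q_\xi=(S(\xi)^*f-f)/\xi$. Since $v_j$ is isolated, $(1-P_j)q_\xi$ is bounded as $\xi\to0$. Moreover $(q_\xi,g)$ is bounded for each $g\in\Dom X$. If $q_\xi$ were unbounded, a subsequence of $q_\xi/\|q_\xi\|$ would converge to a unit vector of $\F_j$ orthogonal to the dense space $\Dom X$. So $q_\xi$ is bounded, and $f\in\Dom X^*$.

By (\ref{green}), $\Im(A_jf,f)=-|If|^2/4\pi\le0$. Suppose that $A_jf=af$ with $a$ real. Then $If=0$, and (\ref{comm}) gives $(T-v_j)X^*f=0$. So $X^*f$ already lies in $\F_j$, and $xf=X^*f=A_jf=af$. This forces $f=0$. \qed

\medskip
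We define $\Psi_j:\F_j\to L^2_+$ by
$$
\Psi_jf(z)=\frac1{2\pi i}\,I(A_j-z)^{-1}f\;,\qquad\hbox{that is,}\qquad\widehat{\Psi_jf}(\xi)=Ie^{-i\xi A_j}f\;.
$$
By Lemma \ref{lem_A}, $e^{-i\xi A_j}\to0$ as $\xi\to\infty$. As in the proof of Proposition \ref{prop_flow}, it follows from (\ref{green}) that $\Psi_j$ is an isometry.

\begin{lemma}\label{lem_limit}
Let $\tau_tf=f(\cdot+v_jt)$. Then $\tau_t\Phi_t\to\Psi_jP_j$ weakly as $|t|\to\infty$.
\end{lemma}
{\it Proof}. It is enough to prove convergence at each $z\in\C_+$. Put $L_t=X^*+t(T-v_j)-z$. For $w\in\Dom X^*$, formula (\ref{Phi}) gives
\begin{equation}\label{Lt}
(\tau_t\Phi_tL_tw)(z)=\frac1{2\pi i}\,Iw\;.
\end{equation}
Since $(T-v_j)w=t^{-1}(L_tw-(X^*-z)w)$, we get $(\tau_t\Phi_t(T-v_j)w)(z)=O(1/|t|)$. The vectors $(T-v_j)w$ are dense in $\F_j^\perp$, so the limit is zero on $\F_j^\perp$.

For $f\in\F_j$ take $w=(A_j-z)^{-1}f$. Then $L_tw=f+(1-P_j)X^*w$, and the second term is a fixed vector of $\F_j^\perp$. So (\ref{Lt}) gives $(\tau_t\Phi_tf)(z)\to\Psi_jf(z)$. \qed

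\begin{theorem}\label{thm_fixed}
Let $U_0\in\E$ with $U_0-U_\infty\in L^2$. For every $j$, the function
$$
Q_j=U_\infty+\Psi_jP_jb+(\Psi_jP_jb)^\dagger
$$
is a solitary wave of speed $v_j$ and degree $m_j$. The remainder
$$
r_J(t)=U(t)-U_\infty-\sum_{j\le J}\big(Q_j(x-v_jt)-U_\infty\big)
$$
satisfies
$$
\lim_{|t|\to\infty}E(r_J(t))=\sum_{j>J}m_j(1-v_j^2)\;,\qquad\lim_{|t|\to\infty}\|r_J(t)\|^2_{L^2}=2\sum_{j>J}\|P_jb\|^2\;,
$$
where $\|P_jb\|$ is the Hilbert-Schmidt norm. In particular $\lim_J\lim_{|t|\to\infty}\|r_J(t)\|_{H^{1/2}}=0$.
\end{theorem}
{\it Proof}. Take any $|t_n|\to\infty$ and the frame $z_n=v_jt_n+i$. By Lemma \ref{lem_limit} and (\ref{explicit}), its limit is $(Q_j,\Psi_jP_j)$, whatever the subsequence. Since $\Psi_j$ is injective, Lemma \ref{lem_frame} applies with ${\cal G}=\F_j$. So $Q_j$ is a solitary wave of speed $v_j$ and degree $m_j$. Frames with different $j$ are orthogonal, and the first limit follows as in Theorem \ref{thm_main}.

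The same expansion works in $L^2$. We have $\|U(t)-U_\infty\|^2=2\|b\|^2$ and $\|Q_j-U_\infty\|^2=2\|P_jb\|^2$. So the second limit equals $2\|b\|^2-2\sum_{j\le J}\|P_jb\|^2$. It remains to see that $b=\sum_jP_jb$. If $g\in\ker K=\ker H_{U_0}$, then $Vg\in L^2_+\cap L^1$. Its Fourier transform is continuous and vanishes on the negative axis, so $b^*g=\int Vg\,dx=0$. \qed

\begin{theorem}\label{thm_rational}
Let $U_0\in\E$ be rational. Then $T$ has a finite number $J$ of eigenvalues in $(-1,1)$, and for every $s\ge0$
$$
\|r_J(t)\|_{H^s}=O(1/|t|)\quad\hbox{as }|t|\to\infty\;,\qquad\sup_{t\in\R}\|U(t)-U_\infty\|_{H^s}<\infty\;.
$$
\end{theorem}
{\it Proof}. The Hankel operator of a rational function has finite rank, so $\F=(\ker K)^\perp=\bigoplus_j\F_j$ is finite dimensional. It contains the range of $b$, and it lies in $\Dom X^*$ by Lemma \ref{lem_A}. It is invariant under $S(\xi)^*$, because $\ker K$ is invariant under $S(\xi)$. Hence (\ref{explicit}) involves only the matrix $X^*+tT$ acting on $\F$.

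By Lemma \ref{lem_stab} this matrix has no real eigenvalue. So $t\mapsto U(t)-U_\infty$ is real analytic with values in every $H^s$, and in particular it is locally bounded.

For large $|t|$ we apply finite dimensional perturbation theory \cite[Chapter II]{K} to $T+X^*/t$. It gives a matrix $G_t=1+O(1/|t|)$ such that
$$
G_t^{-1}(X^*+tT)G_t=\bigoplus_j\big(v_jt+A_j(t)\big)\;,\qquad A_j(t)=A_j+O(1/|t|)\;.
$$
Therefore
$$
b_t(x)=\frac1{2\pi i}\sum_jIG_t\big(A_j(t)-(x-v_jt)\big)^{-1}P_jG_t^{-1}b\;.
$$
By Lemma \ref{lem_A}, the map $A\mapsto(A-x)^{-1}$ is smooth near $A_j$ with values in $H^s(\R)$. So the $j$-th term differs from $\Psi_jP_jb\,(x-v_jt)$ by $O(1/|t|)$ in $H^s$. Both statements follow. \qed

\section{The classical hermitian symmetric spaces}

Let $M\subset\g$ be a compact irreducible hermitian symmetric space. We realize it as the adjoint orbit of an element $\mu_0$ such that ${\rm ad}_{\mu_0}$ has eigenvalues $0,\pm i$. The half-wave maps equation with target $M$ is
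$$
\partial_t\mu=-[\mu,|D|\mu]\;.
$$
It is shown in \cite[Section 6]{BQT} that in the classical cases $\g$ has a representation $R$ in which $R(\mu_0)$ has exactly two eigenvalues, differing by $i$. This is the defining representation for Grassmannians, for $Sp(n)/U(n)$ and for $SO(2n)/U(n)$. For quadrics it is the spin representation. For a suitable real constant $c$, the map $\mu\mapsto U=-2iR(\mu)+c$ embeds $M$ in a Grassmannian and turns the equation into (\ref{hwm}).

\begin{proposition}
The flow of Proposition \ref{prop_flow} preserves the maps with values in $M$. For such maps, the solitary waves in Theorems \ref{thm_main}, \ref{thm_fixed} and \ref{thm_rational} take values in $M$.
\end{proposition}
{\it Proof}. By continuity of the flow and Remark \ref{rem_dense}, it is enough to prove the first statement for rational $U_0$. The solution is then analytic in $t$ with values in $U_\infty+H^s$, for every $s$. The bracket $-\frac i2[\cdot,\cdot]$ preserves $iR(\g)$ and ignores scalars. By induction, all time derivatives of $U$ at $t=0$ take values in $iR(\g)$. Hence $U(t)-U_0$ and $|D|U(t)$ take values in $iR(\g)$ for all $t$.

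For fixed $x$, equation (\ref{hwm}) now reads $\partial_tU=[Y,U]$, with $Y=\frac i2|D|U\in R(\g)$. So $U(t,x)$ stays in the orbit $M$. The solitary waves are almost everywhere limits of rescalings of $U(t_n)$, so they also take values in $M$. \qed

\section{Conclusions}

We have shown that the corner of the master equation governs the long time behaviour of half-wave maps on the line. Its eigenvalues are the speeds of the solitary waves that emerge, and their multiplicities are the total degrees. No energy is left over. We close with some questions that our arguments do not answer.

\medskip
\noindent 1) {\it Data without decay}. Theorem \ref{thm_main} allows the waves to change scale by a factor $o(|t|)$. It also allows a multiple eigenvalue to be shared among several frames. Theorem \ref{thm_fixed} excludes both when $U_0-U_\infty\in L^2$. We do not know which of these behaviours actually occur in the rest of the energy space.

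\medskip
\noindent 2) {\it Uniqueness}. Our dynamical results concern the flow that extends the rational one by continuity. We have not shown that every weak solution of finite energy is given by this flow. Theorem \ref{thm_waves}, in contrast, applies to all weak travelling solutions.

\medskip
\noindent 3) {\it Exceptional targets}. The two exceptional hermitian symmetric spaces have no representation of the kind used in Section 8 (see \cite{BQTV}). The operator $N$ is still defined by the first expression in (\ref{master}), but we have no corner on which it closes. Soliton resolution for these two targets remains open.

\begin{thebibliography}{99}

\bibitem{BQT} F. Bonechi, J. Qiu, M. Tarlini, {\it Complete integrability from Poisson-Nijenhuis structures on compact hermitian symmetric spaces}, J. Symplectic Geom. 16 (2018).

\bibitem{BQTV} F. Bonechi, J. Qiu, M. Tarlini, E. Viviani, {\it Nijenhuis tensor and invariant polynomials}, J. Geom. Phys. (2023).

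\bibitem{BN} H. Brezis, L. Nirenberg, {\it Degree theory and BMO. I. Compact manifolds without boundaries}, Selecta Math. 1 (1995).

\bibitem{GG} L. Gassot, P. G\'erard, {\it Infinite-order multisoliton solutions to the Benjamin-Ono equation and soliton resolution}, arXiv:2603.15419.

\bibitem{G} P. G\'erard, {\it Description du d\'efaut de compacit\'e de l'injection de Sobolev}, ESAIM Control Optim. Calc. Var. 3 (1998).

\bibitem{GL1} P. G\'erard, E. Lenzmann, {\it A Lax pair structure for the half-wave maps equation}, arXiv:1707.05028.

\bibitem{GL2} P. G\'erard, E. Lenzmann, {\it Global well-posedness and soliton resolution for the half-wave maps equation with rational data}, arXiv:2412.03351.

\bibitem{GL3} P. G\'erard, E. Lenzmann, {\it The half-wave maps equation on $\mathbb T$: global well-posedness in $H^{1/2}$ and almost periodicity}, arXiv:2602.20895.

\bibitem{K} T. Kato, {\it Perturbation theory for linear operators}, Springer, 1966.

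\bibitem{LS} E. Lenzmann, A. Schikorra, {\it On energy-critical half-wave maps into $\mathbb S^2$}, Invent. Math. 213 (2018).

\bibitem{PS} A. Pressley, G. Segal, {\it Loop groups}, Oxford University Press, 1986.

\bibitem{TT} F. Tang, S.-F. Tian, {\it Sharp well-posedness and soliton resolution for the half-wave maps equation in $H^{1/2}_\bullet$}, arXiv:2610.36676.

\bibitem{ZS} T. Zhou, M. Stone, {\it Solitons in a continuous classical Haldane-Shastry spin chain}, Phys. Lett. A 379 (2015).

\end{thebibliography}

\end{document}
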